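\documentclass[10pt]{amsart}
\usepackage{mathrsfs,amsmath,amsthm,amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\colim}{colim}
\newcommand{\ca}[1]{\mathscr{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Deligne's theorem on super fiber functors over the integers}
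\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, Deligne characterized the rigid tensor categories which come from supergroups, and Sch\"appi characterized the non-rigid tensor categories which come from stacks with the resolution property. Deligne's theorem fails in positive characteristic.

We show that it holds over the integers, and for stacks as well as groups. An abelian tensor category which is generated by objects with duals and has torsion-free unit admits a super fiber functor if and only if its objects with duals are Schur-finite and Nakayama's lemma holds. No noetherian hypothesis is needed and no prime is inverted. At the prime $2$, the sign rule has to be replaced by a form of it over $\Z[\sqrt2]$.

It follows that a tensor category of moderate growth in characteristic $p$ which lifts to characteristic zero is super Tannakian if $p$ is odd, and fibers over $\Ver_4^+$ if $p=2$. We also deduce an intrinsic criterion for the existence of a super fiber functor which is valid in every characteristic.
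\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section:intro}

In \cite{DELIGNE2}, Deligne proved that a rigid abelian tensor category over an algebraically closed field of characteristic zero has a super fiber functor precisely when each of its objects is killed by a Schur functor. When objects have finite length, this condition is equivalent to \emph{moderate growth}: the length of $X^{\otimes n}$ is at most exponential in $n$.

Geometrically, such a category is a single point with a supergroup of automorphisms. The purely even version of the theorem \cite[\S7]{DELIGNE1} was extended from points to stacks by Sch\"appi \cite{SCHAEPPI}. He calls a closed symmetric monoidal Grothendieck abelian category \emph{pre-geometric} if its unit $I$ is finitely presentable and it is generated by objects with duals. Among the $\Q$-linear pre-geometric categories, he characterizes the categories of quasi-coherent sheaves on Adams stacks by means of ranks and exterior powers. A less explicit criterion for ordinary stacks over any ring is given in \cite{SCHAEPPI2}. On the super side, O'Sullivan \cite{OSULLIVAN} treats rigid categories of characteristic zero which need not be abelian.

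In characteristic $p$, the Verlinde categories $\Ver_{p^n}$ provide counterexamples to Deligne's theorem. Benson, Etingof and Ostrik conjecture that every category of moderate growth fibers over their union \cite{BEO}. This is known for Frobenius exact categories \cite{CEO} and for finite categories \cite{CF, OPENAI}. Super Tannakian categories in odd characteristic were characterized by Coulembier \cite{COULEMBIER}. These results concern rigid categories over a field, while Tannaka duality over Dedekind rings, as in \cite{DUONG_HAI}, starts from a given fiber functor.

Here we prove that Deligne's theorem holds for categories which are flat over $\Z$, in the generality of Sch\"appi's. In particular, a category of moderate growth in characteristic zero cannot degenerate to anything exotic at an odd prime. At the prime $2$ it can, and one further category accounts for all such degenerations.

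\begin{dfn}\label{dfn:S}
Let $\OO=\Z[\sqrt2]$, let $H=\OO[d]/(d^2-\sqrt2\,d)$, and put $g=1-\sqrt2\,d$. We write $\ca S$ for the category of $H$-modules. Its tensor product is taken over $\OO$, and the action of $d$ and the symmetry are
\[
d(x\otimes y)=dx\otimes y+gx\otimes dy,\qquad x\otimes y\mapsto y\otimes x-dy\otimes dx .
\]
A \emph{super fiber functor} on a pre-geometric category $\ca C$ is a faithful exact tensor functor from $\ca C$ to the category $\ca S_B$ of modules over a commutative algebra $B\in\ca S$. If there is one, we call $\ca C$ \emph{super geometric}.
\end{dfn}

Once $2$ is inverted, $d/\sqrt2$ is the projection onto an odd part, the symmetry is the Koszul sign rule, and $\ca S_B$ is the category of supermodules over a supercommutative ring. Modulo $\sqrt2$ one obtains the category $\Ver_4^+$. This degeneration was found by Venkatesh \cite[\S2.3]{VENKATESH}, and Lie theory in it is studied in \cite{HU, ETINGOF_HU}.

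We call an object $X$ \emph{Schur-finite} if, for some $n$, a non-zero element of $\Z[\Sigma_n]$ acts as zero on $X^{\otimes n}$. It is \emph{torsion-free} if every non-zero integer acts on it by a monomorphism. The localization of $\ca C$ at a prime $p$ is denoted by $\ca C_{(p)}$.

\begin{thm}\label{thm:main}
Let $\ca C$ be a pre-geometric category with torsion-free unit. The following are equivalent.
\begin{enumerate}
\item[(a)] The category $\ca C$ is super geometric.
\item[(b)] Every object with a dual is Schur-finite, and $\ca C$ satisfies \emph{Nakayama's lemma}: if $M$ is finitely generated and $M\otimes N=0$, then $\Ann(M)N=N$.
\item[(c)] Every object with a dual is Schur-finite, and for every prime $p$ and every $X\in\ca C_{(p)}$ with a dual, the image of $X^\vee\otimes X\to I$ is a direct summand of the unit of $\ca C_{(p)}$.
\end{enumerate}
If $\ca C$ is $\Zp$-linear for some $p$, it is enough to check the second half of (c) in $\ca C$ itself.
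\end{thm}

For $\Q$-linear categories this is the counterpart of Sch\"appi's theorem for superstacks. Most of the work goes into mixed characteristic. The case closest to Deligne's original statement is the following. Say that an $R$-linear pre-geometric category is \emph{transitive over $R$} if $\mathfrak a\mapsto\mathfrak aI$ is a bijection from ideals of $R$ to subobjects of $I$. The representations of a flat affine group scheme over a Dedekind ring are an example.

\begin{cor}\label{cor:ring}
Let $R$ be a torsion-free commutative ring. A transitive category over $R$ is super geometric if and only if its objects with duals are Schur-finite.
\end{cor}

Let $\ca A$ be a rigid abelian tensor category over a field $k$ of characteristic $p$ whose objects have finite length. A \emph{lift of $\ca A$ to characteristic zero} is a transitive category over a torsion-free local ring with residue field $k$ whose base change to $k$ is $\Ind(\ca A)$. For categories with a lift we obtain a sharper form of the conjecture of Benson, Etingof and Ostrik, up to an extension of the ground field.

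\begin{cor}\label{cor:lift}
Suppose that $\ca A$ has moderate growth and lifts to characteristic zero. Then, for some field $K\supseteq k$, there is a faithful exact symmetric monoidal functor from $\ca A$ to super vector spaces over $K$ if $p$ is odd, and to $\Ver_4^+(K)$ if $p=2$.
\end{cor}

Theorem~\ref{thm:main} also gives information about categories with torsion, because it applies to a universal example. In \S\ref{section:torsion} we define objects of \emph{superrank} $(m|n)$ in terms of their dimension and the action of the symmetric groups on their tensor powers. Write $\ca C^s$ for the category of $H$-modules in $\ca C$, and $X\otimes P$ for the free $H$-module on $X$. Away from $2$, this is the sum of $X$ and its parity shift.

\begin{thm}\label{thm:torsion}
Let $p$ be any prime. A $\Zp$-linear pre-geometric category $\ca C$ is super geometric if and only if $X\otimes P\in\ca C^s$ has locally constant superrank for every $X\in\ca C$ with a dual.
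\end{thm}

As in \cite{DELIGNE1, DELIGNE2, SCHAEPPI}, the fiber functor comes from a faithfully flat algebra which trivializes objects and splits epimorphisms. The arguments given there for flatness and faithfulness divide by $n!$, and we replace both. Flatness comes from a form of Cramer's rule built from projective representations of symmetric groups. Faithfulness comes from the properness of flag varieties, which carries a point of characteristic zero to characteristic $p$.

After preliminaries in \S\ref{section:basic}, we prove Cramer's rule in \S\ref{section:cramer}, Theorem~\ref{thm:main} in \S\ref{section:main}, and Theorem~\ref{thm:torsion} in \S\ref{section:torsion}. The two corollaries are proved in \S\ref{section:applications}. There we also show that Nakayama's lemma, the absence of torsion, and the modified sign rule are all needed.

\section{Pre-geometric categories and supermodules}\label{section:basic}

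\subsection{Background and notation}

A \emph{tensor functor} is a cocontinuous symmetric strong monoidal functor between pre-geometric categories. All algebras are commutative. The modules over an algebra $A\in\ca C$ form a pre-geometric category $\ca C_A$. Taking $A=I\otimes\Zp$ and $A=I\otimes\Q$ gives $\ca C_{(p)}$ and $\ca C_\Q$. An object which vanishes in every $\ca C_{(p)}$ is zero.

Objects with duals are flat. The finitely generated objects are their quotients, and the finitely presentable objects are the cokernels of morphisms between them. For every epimorphism $M\to I$ there is a morphism $Z\to M$ such that $Z$ has a dual and $Z\to I$ is an epimorphism. Since there are enough flat objects, a short exact sequence whose last term is flat stays exact after tensoring, and its first term is flat if and only if its middle term is (compare \cite[Lemma~5.15]{SCHAEPPI}). If $I$ is torsion-free, so is every flat object.

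An \emph{ideal} is a subobject $J\subseteq I$, and $JM$ is the image of $J\otimes M\to M$. Every proper ideal lies in a maximal ideal, and maximal ideals are prime. The annihilator $\Ann(M)$ is the largest $J$ with $JM=0$. If $Z\to M$ is an epimorphism and $Z$ has a dual, then $\Ann(M)$ is the kernel of $I\to Z^\vee\otimes M$. Hence exact tensor functors preserve annihilators of finitely generated objects.

If $Z$ has a dual, the \emph{content} of $f\colon M\to Z$ is the image of the corresponding morphism $Z^\vee\otimes M\to I$. It is the smallest ideal $J$ with $f\otimes I/J=0$. For a tensor functor $F$, the content of $Ff$ is the image of $FJ\to I$. The content of $\id_Z$ is the \emph{trace ideal} $\tau(Z)$. We have
\[
\tau(Z)Z=Z,\qquad \tau(Z)^2=\tau(Z),\qquad \tau(Z\otimes Z')=\tau(Z)\tau(Z').
\]

\subsection{Flatness and localization}

We begin with two observations. The first is that, if $Z$ has a dual and $q\colon Z\to I$ is an epimorphism, then the \v Cech complex
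\begin{equation}\label{eqn:cech}
\cdots\to Z^{\otimes3}\to Z^{\otimes2}\to Z\to I\to0
\end{equation}
is exact. Indeed, tensoring with $q$ is a null-homotopic map, so $q\otimes K$ is both zero and an epimorphism for each homology object $K$. The second is a test for flatness.

\begin{lemma}\label{lemma:factor}
Let $\varphi\colon M\to M'$ be a morphism. Suppose that there is an epimorphism $u\colon W\to I$ such that $u\otimes\varphi\colon W\otimes M\to M'$ factors through a flat object $Z$. Then for every monomorphism $N\to N'$, the morphism $\varphi\otimes N$ kills the kernel $K$ of $M\otimes N\to M\otimes N'$.
\end{lemma}

\begin{proof}
The morphism $W\otimes K\to Z\otimes N$ vanishes, since it vanishes in $Z\otimes N'$. Moreover $u\otimes K$ is an epimorphism.
\end{proof}

\begin{lemma}\label{lemma:flat}
The following hold in any pre-geometric category.
\begin{enumerate}
\item[(i)] An extension of objects with duals has a dual. So does the kernel of an epimorphism from an object with a dual to an invertible object.
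\item[(ii)] A short exact sequence of objects with duals remains exact after dualizing and after applying a tensor functor.
\item[(iii)] A flat algebra $A$ is faithfully flat if and only if $A\neq\m A$ for all maximal ideals $\m$. The tensor product of any set of faithfully flat algebras is faithfully flat.
\item[(iv)] Tensor functors preserve faithfully flat algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N$ is finitely presentable and $M$ is flat, a presentation of $N$ shows that
\begin{equation}\label{eqn:hom}
[N,I]\otimes M\cong[N,M].
\end{equation}
Thus flat finitely presentable objects have duals. Together with \eqref{eqn:cech}, this gives (i).

For (ii), let $i\colon K\to Z$ be the monomorphism of the sequence and let $C$ be the cokernel of $i^\vee$. Then $[C,N]=\ker(i\otimes N)=0$ for all $N$, so $i^\vee$ is an epimorphism. Therefore $(Fi)^\vee$ is an epimorphism and $Fi$ is a monomorphism for every tensor functor $F$.

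For (iii), suppose that $N\neq0$. Then $Z^\vee\otimes N$ contains $I/J$ for some $Z$ with a dual and some proper ideal $J$. If $A\otimes N=0$, flatness gives $A=JA$. This proves the criterion. An infinite tensor product is the filtered colimit of the finite ones, and its unit remains non-zero modulo $\m$ because $I$ is finitely presentable.

For (iv), write the faithfully flat algebra $A$ as a filtered colimit of finitely presentable objects, with structure maps $\varphi_i\colon N_i\to A$ and compatible lifts $\eta_i\colon I\to N_i$ of the unit. By \eqref{eqn:hom}, $\varphi_i$ is a morphism $I\to[N_i,I]\otimes A$. Covering $[N_i,I]$ by objects with duals, we find an epimorphism $u\colon W\to I$, an object $Z$ with a dual, and a morphism $\psi\colon N_i\to Z$ such that $u\otimes\varphi_i$ factors through $W\otimes\psi$. We may assume that $W$ has a dual. These data are preserved by $F$, so $FA$ is flat by Lemma~\ref{lemma:factor}. Modulo the content of $\psi\eta_i$ the unit of $A$ vanishes, so this content is $I$. Hence each $F\eta_i$ is non-zero modulo every maximal ideal. The same is then true of the unit of $FA$.
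\end{proof}

\begin{lemma}\label{lemma:localization}
Let $\mathcal J$ be a set of finitely generated ideals of $\ca C$ which is closed under finite products. Call an object \emph{$\mathcal J$-null} if each of its finitely generated subobjects is killed by a member of $\mathcal J$. The quotient $\ca C[\mathcal J^{-1}]$ of $\ca C$ by the $\mathcal J$-null objects is pre-geometric, and the quotient functor is an exact tensor functor. Every finitely generated object of the quotient comes from a finitely generated object of $\ca C$. A tensor functor $F$ with $F(I/J)=0$ for all $J\in\mathcal J$ factors through the quotient.
\end{lemma}

\begin{proof}
The null objects form a localizing subcategory which is closed under tensoring with any object and is killed by $F$. Let $f$ have null kernel and cokernel. We claim that $f\otimes L$ has the same property for all $L$, and that $Ff$ is invertible.

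For epimorphisms this follows from right exactness. By passing to filtered colimits, it remains to treat a monomorphism $f\colon M\to N$ whose cokernel is killed by some $J\in\mathcal J$. Choose $u\colon W\to I$ with image $J$, where $W$ has a dual. There is an $h\colon W\otimes N\to M$ with $fh=u\otimes N$, and then $h(W\otimes f)=u\otimes M$. It follows that $J$ kills $\ker(f\otimes L)$, and that the image of the epimorphism $Fu$ kills $\ker(Ff)$. This proves the claim, so the tensor product and $F$ descend. They remain cocontinuous because the quotient functor has a fully faithful right adjoint.

The quotient is a Grothendieck category generated by objects with duals. Its unit is finitely generated: if a directed union of ideals contains a member of $\mathcal J$, then so does one of its terms. By \eqref{eqn:cech}, whose proof uses no finiteness, an epimorphism from a finitely generated object to the unit has finitely generated kernel. Hence the unit is finitely presentable \cite[V.3.4]{STENSTROM}. The remaining assertion holds because every object of $\ca C$ is the directed union of its finitely generated subobjects.
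\end{proof}

\subsection{Supermodules over \texorpdfstring{$\Z[\sqrt2]$}{Z[sqrt 2]}}

The algebra $H$ is a Hopf order in the group algebra of $\{1,g\}$ over $\Q(\sqrt2)$. The axioms of a symmetry can be checked after tensoring with $\Q$, so $\ca S$ is a pre-geometric category. Its objects with duals are those which are free of finite rank over $\OO$. Write $P$ for the regular module and $\Pi$ for $\OO$ with $d=\sqrt2$. Over $\Q$, the object $\Pi$ is the odd line and $P\cong I\oplus\Pi$. We abbreviate $P^{\oplus N}$ to $P^N$.

\begin{lemma}\label{lemma:S}
The following hold in $\ca S$.
\begin{enumerate}
\item[(i)] The object $P$ is a projective generator with quotient $I$. We have $P^\vee\cong P\cong\Pi\otimes P$, $P\otimes P\cong P^2$, and $\Pi\otimes\Pi\cong I$.
\item[(ii)] We have $\Sym(P)=\OO[x,y]/(y^2)$, where $y=dx$. In particular, each $\Sym^r(P^N)$ has a dual.
\item[(iii)] If $b$ is an element of an algebra $B$, then $n(b)=b\cdot g(b)$ is killed by $d$. It is therefore a morphism $I\to B$.
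\item[(iv)] The quotient of an algebra by a maximal ideal is a field on which $d$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $H$ is a Frobenius algebra, and that over any Hopf algebra the module $M\otimes H$ is free on the underlying module of $M$.

Commutativity in $\ca S$ reads $ab=ba-db\,da$. With $y=db$ it gives $y^2=0$ and $ay=y\,g(a)$. Thus $\Sym^r(P)$ is spanned by $x^r$ and $x^{r-1}y$ for $r\geq1$. These are independent over $\Q$, which proves (ii). In $\Sym(P)$ we have $n(x)=x^2-\sqrt2\,xy$, $d(x^2)=2xy$ and $d(xy)=\sqrt2\,xy$, whence (iii). Finally, $db$ generates a $d$-stable ideal of square zero, which gives (iv).
\end{proof}

An \emph{$\ca S$-category} is a pre-geometric category with a tensor functor from $\ca S$. We keep the names $P$ and $\Pi$ for the images of these objects. The target of a tensor functor out of an $\ca S$-category is regarded as an $\ca S$-category by composition.

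For any pre-geometric $\ca C$, the formulas of Definition~\ref{dfn:S} make the category $\ca C^s$ of $H$-modules in $\ca C$ an $\ca S$-category. The functor $X\mapsto X\otimes\OO$, with $d=0$, is a faithful exact tensor functor $\ca C\to\ca C^s$, which we suppress from the notation. Every finitely generated object of $\ca C^s$ is a quotient of $X\otimes P$ for some $X\in\ca C$ with a dual. The forgetful functor $\ca C^s\to\ca C_{I\otimes\OO}$ is strong monoidal, though not symmetric.

\section{Cramer's rule and Nakayama's lemma}\label{section:cramer}

In characteristic zero, Schur functors can take the place of the minors in Fitting's lemma; see \cite{EISENBUD_WEYMAN}. We need an integral substitute. Projective modules over symmetric groups supply one. Their relevance to tensor categories of characteristic $p$ is familiar from \cite{CEO, COULEMBIER2}.

Suppose for the moment that $\ca C$ is $\Zp$-linear. The letter $Q$ always denotes a finitely generated projective $\Zp[\Sigma_n]$-module, for some $n$. For $0\leq j\leq n$ and $Z\in\ca C$ put
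\[
\nu_j=\sum_{\sigma\in\Sigma_j}\sigma\otimes\sigma\colon Q\otimes Z^{\otimes j}\to Q\otimes Z^{\otimes j}.
\]
Since $Q$ is projective over $\Sigma_j$, it has a $\Zp$-linear endomorphism $\theta$ with $\sum_{\sigma\in\Sigma_j}\sigma\theta\sigma^{-1}=1$. Then $\nu_j\theta\nu_j=\nu_j$. The image $\Phi_Q^j(Z)$ of $\nu_j$ is therefore a direct summand. It is isomorphic to the coinvariants $(Q\otimes Z^{\otimes j})_{\Sigma_j}$ and is preserved by tensor functors. If $Z$ has a dual, the content of $\nu_j$ is $\tau(\Phi^j_QZ)$. We write $\Phi_Q$ for $\Phi_Q^n$.

For $f\colon Z_1\to Z_0$, the morphism
\[
c_j(f)=\nu_j\circ(Q\otimes f^{\otimes j})
\]
will play the part of the matrix of $j\times j$ minors.

\begin{lemma}[Cramer's rule]\label{lemma:cramer}
Let $f\colon Z_1\to Z_0$ be a morphism whose target has a dual, and let $\pi\colon Z_0\to M$ be its cokernel. Let $k<n$, and let $J$ be the content of $c_k(f)$.
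\begin{enumerate}
\item[(i)] If $\Phi^{k+1}_Q(Z_0)=0$, then $JM=0$.
\item[(ii)] If $c_{k+1}(f)=0$ and $J=I$, then $M$ is flat.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the morphism
\[
h=\nu_{k+1}\circ(Q\otimes f^{\otimes k}\otimes Z_0)\colon Q\otimes Z_1^{\otimes k}\otimes Z_0\to Q\otimes Z_0^{\otimes k}\otimes Z_0 .
\]
In a summand with $\sigma\notin\Sigma_k$, the last tensor factor of the output has passed through $f$, so it is killed by $\pi$. Hence $(\id\otimes\pi)h=c_k(f)\otimes\pi$. Put $W=(Q\otimes Z_0^{\otimes k})^\vee\otimes Q\otimes Z_1^{\otimes k}$. By duality, $c_k(f)$ and $h$ correspond to a morphism $u\colon W\to I$ with image $J$ and a morphism $h'\colon W\otimes Z_0\to Z_0$, and
\[
\pi h'=u\otimes\pi .
\]
In case (i) we have $h'=0$, so $JM=0$. In case (ii) we have $h(\id\otimes f)=c_{k+1}(f)=0$, so $h'$ factors through $W\otimes M$. Thus $u\otimes\id_M$ factors through $Z_0$, and Lemma~\ref{lemma:factor} applies.
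\end{proof}

\begin{dfn}
An object $X$ with a dual in a $\Zp$-linear pre-geometric category is \emph{$p$-uniform} if $\Phi_Q(X)=0$ for some $Q\neq0$, and $\tau(\Phi_QX)$ is a direct summand of $I$ for all $Q$. A pre-geometric category $\ca C$ has \emph{enough uniform objects} if, for every $p$, each finitely generated object of $\ca C_{(p)}$ is a quotient of a $p$-uniform object.
\end{dfn}

Tensor functors preserve $p$-uniform objects. So if $\ca C$ has enough uniform objects, then so does every $\ca C_A$.

\begin{prop}\label{prop:nakayama}
Let $\ca C$ be pre-geometric.
\begin{enumerate}
\item[(i)] If $\ca C$ is $\Zp$-linear and each finitely generated object is a quotient of a $p$-uniform one, then $\ca C$ satisfies Nakayama's lemma.
\item[(ii)] The category $\ca C$ satisfies Nakayama's lemma if and only if every $\ca C_{(p)}$ does. This is the case if $\ca C$ has enough uniform objects.
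\item[(iii)] If $\ca C$ satisfies Nakayama's lemma, then all trace ideals are direct summands.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), write $M$ as the cokernel of $f\colon Z_1\to Z_0$ with $Z_0$ $p$-uniform, and choose $Q\neq0$ with $\Phi^n_Q(Z_0)=0$. After decomposing $\ca C$ into a finite product, we may assume that each $\tau(\Phi^j_QZ_0)$ is $0$ or $I$. It is $I$ for $j=0$, so there is a $k$ with $\tau(\Phi^k_QZ_0)=I$ and $\Phi_Q^{k+1}Z_0=0$. By Lemma~\ref{lemma:cramer}(i), the content $J$ of $c_k(f)$ lies in $\Ann(M)$. If $M\otimes N=0$, then $f\otimes N$ is an epimorphism, and hence so is $f^{\otimes k}\otimes N$. Therefore $JN=\tau(\Phi^k_QZ_0)N=N$.

Part (ii) holds because every finitely generated object of $\ca C_{(p)}$ is the localization of a finitely generated object of $\ca C$, and localization preserves its annihilator.

For (iii), the equation $X\otimes I/\tau(X)=0$ gives $\Ann(X)+\tau(X)=I$. The product of these two ideals is zero, so the sum is direct.
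\end{proof}

If $X$ has a dual and $I$ is torsion-free, then $X$ is Schur-finite if and only if $S_\lambda(X\otimes\Q)=0$ for some partition $\lambda$. This vanishing passes to all partitions containing $\lambda$, and the class of such objects is closed under tensor products \cite[\S1]{DELIGNE2}.

\begin{lemma}\label{lemma:core}
Suppose that $\ca C$ is $\Zp$-linear with torsion-free unit. If $X$ has a dual and is Schur-finite, then $\Phi_Q(X)=0$ for some $Q\neq0$.
\end{lemma}

\begin{proof}
The partition $\mu_r=(p-1)\cdot(r,r-1,\dots,1)$ has first-column hook lengths $rp-1,\dots,2p-1,p-1$, so it is a $p$-core. Its Specht module $Q$ over $\Zp$ lies in a block of defect zero and is projective. For large $r$ we have $\mu_r\supseteq\lambda$. Then $\Phi_Q(X)$ is torsion-free and vanishes in $\ca C_\Q$.
\end{proof}

\begin{example}\label{example:S}
Every object $U\in\ca S_{(p)}$ with a dual is Schur-finite. It is free over $\OO\otimes\Zp$, so $\tau(U)=I$ unless $U=0$. Hence $\ca S$ and all $\ca S_B$ have enough uniform objects. Moreover, for each such $U$ there are $Q$ and $k$ with
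\[
\tau(\Phi_Q^kU)=I\quad\text{and}\quad\Phi_Q^{k+1}U=0 .
\]
\end{example}

\begin{dfn}
A pre-geometric category is \emph{admissible} if its unit is torsion-free and it satisfies Condition~(b) of Theorem~\ref{thm:main}.
\end{dfn}

\begin{lemma}\label{lemma:admissible}
Conditions (b) and (c) of Theorem~\ref{thm:main} are equivalent, and the last sentence of that theorem holds. If $\ca C$ is admissible, then it has enough uniform objects, $\ca C_A$ is admissible for every torsion-free algebra $A$, and $\ca C^s$ is admissible.
\end{lemma}

\begin{proof}
Parts (ii) and (iii) of Proposition~\ref{prop:nakayama} show that (b) implies (c). If (c) holds at $p$, then objects with duals become $p$-uniform in $\ca C_{(p)}$ by Lemma~\ref{lemma:core}. So Nakayama's lemma holds in $\ca C_{(p)}$. This proves the first sentence, and shows that admissible categories have enough uniform objects.

It follows that $\ca C_A$ satisfies Nakayama's lemma. Its objects with duals are quotients of objects $A\otimes X$, where $X$ has a dual, so they are Schur-finite.

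Likewise, the objects with duals in $\ca C^s$ are quotients of Schur-finite objects $X\otimes P$. The forgetful functor to $\ca C_{I\otimes\OO}$ is bijective on ideals and preserves trace ideals, also after localization. Its target is admissible, so $\ca C^s$ satisfies (c).
\end{proof}

The last lemma of this section makes ranks locally constant. It concerns sums of copies of $P$ because, at the prime $2$, an even line can be deformed into an odd one.

\begin{lemma}\label{lemma:rank}
Let $Y$ be an object with a dual in a $\Zp$-linear $\ca S$-category $\ca C$. Suppose that every $\tau(\Phi_QY)$ is a direct summand, and that there is an $N_0$ such that $\Phi_Q(P^{N_0})=0$ in $\ca S_{(p)}$ implies $\Phi_Q(Y)=0$. Then $\ca C$ is a finite product of categories, for each of which there is an $N$ with the following property: if $F$ is a tensor functor from that factor to a non-zero category and $FY\cong P^{N'}$, then $N'=N$.
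\end{lemma}

\begin{proof}
For each $N$, choose $Q$ and $k$ as in Example~\ref{example:S} for $U=P^N$, and put $\Psi_N=\Phi_Q^{k+1}$. Then $\Psi_N(P^{N'})=0$ for $N'\leq N$. For $N'>N$, Lemma~\ref{lemma:cramer}(i) applied to the inclusion $P^N\to P^{N'}$ shows that $\Psi_N(P^{N'})$ is non-zero in $\ca S_{(p)}$. Its trace ideal is therefore $I$. Decompose $\ca C$ so that the trace ideals of $\Psi_0Y,\dots,\Psi_{N_0}Y$ are $0$ or $I$ on each factor, and take the least $N$ with $\Psi_NY=0$.
\end{proof}

\section{Super geometric categories without torsion}\label{section:main}

\subsection{Overview}

The prime $2$ prevents us from writing an object $X$ locally as a sum of copies of $I$ and $\Pi$. We trivialize $X\otimes P$ instead.

\begin{dfn}
An object $Y$ with a dual in an $\ca S$-category is \emph{locally free} if there is a faithfully flat algebra $A_1\times\dots\times A_r$ such that $A_i\otimes Y\cong A_i\otimes P^{N_i}$ as $A_i$-modules, for suitable $N_i$.
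\end{dfn}

The algebra which trivializes $X\otimes P$ will be assembled from localizations of symmetric algebras. To see that it is non-zero at a given closed point, we only need one tensor functor which meets that point and trivializes $X\otimes P$. This functor need not be exact. We construct it from the closure of a point of characteristic zero in a flag variety of $X$. The same functors show that the standard presentation of a symmetric power has constant rank, and then Cramer's rule gives flatness.

\subsection{Proof of Theorem~\ref{thm:main}}

The theorem rests on four propositions, which are proved in \S\S\ref{section:assembly}--\ref{section:trivialize}.

\begin{prop}\label{prop:assembly}
Let $\ca C$ be an $\ca S$-category in which every finitely generated object is a quotient of a locally free one. Then there are a faithfully flat algebra $A\in\ca C$, an algebra $B\in\ca S$, and an equivalence $\ca C_A\simeq\ca S_B$ of $\ca S$-categories.
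\end{prop}

\begin{prop}\label{prop:points}
Let $X$ be an object with a dual in an admissible $\ca S$-category. There is an $N_0$ such that, for every maximal ideal $\m$, some tensor functor $F$ satisfies $F(I/\m)\neq0$ and $F(X\otimes P)\cong P^N$ with $N\leq N_0$.
\end{prop}

\begin{prop}\label{prop:sym}
Let $X$ be an object with a dual in an admissible $\ca S$-category. Then $\Sym^r(X\otimes P)$ is flat for all $r$.
\end{prop}

\begin{prop}\label{prop:trivialize}
Let $Y$ be an object with a dual in an $\ca S$-category with enough uniform objects. Suppose that:
\begin{enumerate}
\item[(i)] the symmetric powers of $Y\otimes P$ and $Y^\vee\otimes P$ are flat;
\item[(ii)] there is an $N_0$ such that, for every maximal ideal $\m$, some tensor functor $F$ satisfies $F(I/\m)\neq0$ and $FY\cong P^N$ with $N\leq N_0$.
\end{enumerate}
Then $Y$ is locally free.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
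By Lemma~\ref{lemma:admissible}, it remains to compare (a) and (b). The category $\ca S_B$ satisfies Nakayama's lemma by Example~\ref{example:S} and Proposition~\ref{prop:nakayama}. Its objects with duals are quotients of the $B\otimes P^N$, so they are Schur-finite. Faithful exact tensor functors reflect both properties. Thus (a) implies (b).

Conversely, let $\ca C$ be admissible. Then so is $\ca C^s$. By Propositions~\ref{prop:points}, \ref{prop:sym} and \ref{prop:trivialize}, the object $X\otimes P$ is locally free for every $X\in\ca C^s$ with a dual. Proposition~\ref{prop:assembly} now gives the super fiber functor $\ca C\to\ca C^s\to(\ca C^s)_A\simeq\ca S_B$.
\end{proof}

\begin{rmk}
With this notation, $(\ca C^s)_{A\otimes A}\simeq\ca S_\Gamma$ for an algebra $\Gamma$, and $(B,\Gamma)$ is a flat Hopf algebroid in $\ca S$. Faithfully flat descent identifies $\ca C^s$ with its category of comodules. In this sense $\ca C^s$ consists of the quasi-coherent sheaves on an Adams superstack.
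\end{rmk}

\subsection{From locally free generators to a fiber functor}\label{section:assembly}

The following argument has the same outline as the one in \cite[\S5]{SCHAEPPI}.

\begin{proof}[Proof of Proposition~\ref{prop:assembly}]
We first show that, for an epimorphism $q\colon P^N\to I$ in any $\ca S$-category, $q\otimes P$ splits over a faithfully flat algebra. The morphism $q$ extends to an algebra morphism from $T=\Sym(P^N)$ to $I$. If $x_i$ generates the $i$-th copy of $P$, then $n(x_i)$ gives an endomorphism $n_i$ of $I$. By Lemma~\ref{lemma:S}(ii), the algebra $\Sym(P)/(n(x))$ vanishes in degrees at least $3$. So the image of $q^{\otimes r}$ lies in $\sum n_iI$ for large $r$, and $\sum n_iI=I$. Hence $\prod_iI[n_i^{-1}]$ is faithfully flat. Over $T[n(x_i)^{-1}]$, the universal morphism $P^N\to I$ is an epimorphism. It splits after tensoring with $P$, since $P$ is projective in $\ca S$. Base change gives a section of $q\otimes P$ over $I[n_i^{-1}]$.

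For each isomorphism class of locally free objects $Y$, choose a trivializing algebra. For each epimorphism $q\colon Y\to I$ from such an object, choose a faithfully flat algebra which splits $q\otimes P$; this is possible by first trivializing $Y$. Let $A$ be the tensor product of all these algebras. Each $A\otimes Y$ is a direct summand of some $A\otimes P^N$, so $A\otimes P$ generates $\ca C_A$.

To see that $A\otimes P$ is projective, let $M\to A\otimes P$ be an epimorphism of $A$-modules. Pull back $M\otimes P^\vee\to A\otimes P\otimes P^\vee$ along the canonical morphism from $I$. We find a locally free $Y$, an epimorphism $q\colon Y\to I$, and a morphism $Y\otimes P\to M$ lying over $q\otimes P$. A section of $A\otimes q\otimes P$ then yields a section of $M\to A\otimes P$.

The right adjoint of $\ca S\to\ca C_A$ is represented by $A\otimes P$, so it is faithful and exact. By \cite[Proposition~3.8]{SCHAEPPI}, a tensor functor with such a right adjoint is equivalent to base change along an algebra $B$.
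\end{proof}

In characteristic zero, local freeness follows from Deligne's argument \cite[\S2]{DELIGNE2}. Nakayama's lemma is what makes the resulting algebra faithfully flat.

\begin{lemma}\label{lemma:char0}
In a $\Q$-linear admissible $\ca S$-category, $X\otimes P$ is locally free for every $X$ with a dual.
\end{lemma}

\begin{proof}
For $Z$ with a dual, put $D(Z)=\Sym(Z\oplus Z^\vee)[\delta^{-1}]$, where $\delta$ is the coevaluation. This algebra is flat, and over it the unit is a direct summand of $Z$. The power $\delta^k$ is the coevaluation of $\Sym^kZ$. So if $D(Z)$ and $D(Z\otimes\Pi)$ both vanish modulo $\m$, then $\Sym^kZ$ and $\Lambda^kZ$ vanish modulo $\m$ for some $k$. Every partition of $k^2$ has at least $k$ rows or at least $k$ columns, so $Z^{\otimes k^2}$ vanishes modulo $\m$ as well. Thus $\tau(Z)\subseteq\m$. Since $\tau(Z)$ is a direct summand, the algebra
\[
D(Z)\times D(Z\otimes\Pi)\times I/\tau(Z)
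\]
is faithfully flat. Over each factor, $Z$ splits off $I$, splits off $\Pi$, or is zero.

Start with $Z=X$, and repeat the construction with the complementary summands. This is allowed because the categories of modules are again admissible. If $S_\lambda X=0$ and $I^m\oplus\Pi^n$ is a summand of $X$ over a non-zero algebra, then $(m+1)(n+1)\leq|\lambda|$ by \cite[1.9]{DELIGNE2}. So the process stops. Finally, $(I^m\oplus\Pi^n)\otimes P\cong P^{m+n}$.
\end{proof}

\subsection{Reaching a closed point by means of flags}\label{section:points}

We need a version of Deligne's splitting algebra \cite[Lemme~7.14]{DELIGNE1}.

\begin{lemma}\label{lemma:split}
In an $\ca S$-category with torsion-free unit, every short exact sequence $0\to P^j\to Y\to P\to0$ splits over a faithfully flat algebra.
\end{lemma}

\begin{proof}
Tensor the sequence with $P^\vee$, pull it back along the coevaluation, and dualize. By Lemma~\ref{lemma:flat} this gives an exact sequence
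\[
0\to I\xrightarrow{\,e\,}E\to P^{2j}\to0,
\]
and it suffices to split this one. It splits over $A=\Sym(E)/(e-1)=\colim_r\Sym^rE$. There are exact sequences
\[
\Sym^{r-1}E\xrightarrow{\,e\,}\Sym^rE\to\Sym^r(P^{2j})\to0,
\]
whose last terms are flat by Lemma~\ref{lemma:S}(ii). The first map is a monomorphism over $\Q$, because $E^{\otimes r}$ has a filtration with associated graded $(I\oplus P^{2j})^{\otimes r}$ and coinvariants are then exact. If $\Sym^{r-1}E$ is flat, it is torsion-free, so the first map is a monomorphism and $\Sym^rE$ is flat. By induction, $I\to A$ is a monomorphism with flat cokernel. Hence $A$ is faithfully flat.
\end{proof}

The projective bundles used below are of the kind studied in \cite{BRANDENBURG}. Property~$(*)$ expresses their properness.

\begin{proof}[Proof of Proposition~\ref{prop:points}]
Call the category $\ca C$ and fix $\m$. We consider tensor functors $F\colon\ca C\to\ca D$ and $\omega\colon\ca D\to\ca S_K$ of $\ca S$-categories, where $K$ is a field of characteristic zero, which satisfy
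\[
M\text{ finitely generated and }\omega(M)\neq0\quad\Longrightarrow\quad M\otimes F(I/\m)\neq0.\tag{$*$}
\]

\emph{Step 1: there is such a pair with $F=\id$.} By Lemma~\ref{lemma:char0} and Proposition~\ref{prop:assembly}, there is an exact tensor functor $w\colon\ca C\to\ca C_\Q\to\ca S_B$ of $\ca S$-categories which is faithful on $\ca C_\Q$. Here $B$ is a supercommutative $\Q$-algebra. Let $J\not\subseteq\m$ be a finitely generated ideal. Its powers are non-zero and torsion-free, so the finitely generated ideal $w(J)$ is not nilpotent. It defines a non-empty quasi-compact open subset $U_J$ of $\Spec B_{\mathrm{red}}$, and $U_{JJ'}=U_J\cap U_{J'}$. The constructible topology is compact, so the sets $U_J$ have a common point.

Let $K$ be its residue field and let $\omega=K\otimes_Bw(-)$. Then $\omega(I/J)=0$ for all $J$ as above. If $M$ is finitely generated and $M\otimes I/\m=0$, Nakayama's lemma shows that one such $J$ kills $M$. Hence $\omega(M)=0$, which proves $(*)$.

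\emph{Step 2: passing to a projective bundle.} Let $(\ca D,F,\omega)$ satisfy $(*)$. Let $Z\in\ca D$ have a dual, and let $\ell\colon\omega(Z)\to K$ be an epimorphism. The $\Z$-graded modules over $R=\Sym(Z)$ form a pre-geometric category, with no signs in the symmetry. Let $\ca D'$ be its localization at the powers of the irrelevant ideal $R_+$, as in Lemma~\ref{lemma:localization}, and let $F'$ be the composite $\ca C\to\ca D\to\ca D'$. In $\ca D'$ there is an epimorphism from $Z$ to the invertible object $L=R(1)$. This object becomes trivial over the faithfully flat algebra $\bigoplus_{n\in\Z}R(n)$.

The morphism $\ell$ makes $K$ an $\omega(R)$-algebra. The tensor functor $M\mapsto K\otimes_{\omega(R)}\omega(M)$ kills the $R/R_+^n$, so it induces $\omega'\colon\ca D'\to\ca S_K$ extending $\omega$.

We check $(*)$ for $(\ca D',F',\omega')$. A finitely generated object of $\ca D'$ is represented by a finitely generated graded module $M$. Such a module vanishes in $\ca D'$ if and only if $M_k=0$ for all large $k$. If $\omega'(M)\neq0$, then $\omega(M_k)\neq0$ for arbitrarily large $k$. Each $M_k$ is finitely generated in $\ca D$, so $M_k\otimes F(I/\m)\neq0$ for these $k$. Thus the finitely generated graded module $M\otimes F(I/\m)$ is non-zero in $\ca D'$.

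\emph{Step 3: constructing a flag.} If $Z$ has a dual and $\omega(Z)\neq0$, then Step~2 applies to $Z$ or to $Z\otimes\Pi$. We obtain an exact sequence
\[
0\to Z'\to Z\to L\otimes\Pi^{\otimes\varepsilon}\to0,\qquad\varepsilon\in\{0,1\}.
\]
By Lemma~\ref{lemma:flat}, $Z'$ has a dual and the sequence is preserved by all tensor functors. In particular, the total dimension of $\omega'(Z')$ is one less than that of $\omega(Z)$.

Start with $Z=X$, and let $N$ be the total dimension of $\omega(X)$. If $S_\lambda(X\otimes\Q)=0$, then $N\leq N_0=|\lambda|$. After $N$ steps we reach a triple $(\ca D,F,\omega)$ which satisfies $(*)$ and a subobject $Z\subseteq FX$ with a dual such that $\omega(Z)=0$. The quotient $FX/Z$ is an iterated extension of $N$ objects of the form $L\otimes\Pi^{\otimes\varepsilon}$.

\emph{Step 4: splitting the flag.} Let $J$ be the largest ideal of $\ca D$ whose inclusion is sent to zero by $\omega$. Then $I/J$ is torsion-free because $K$ has characteristic zero, and $\tau(Z)\subseteq J$. Since $\omega(I/J)=K$, property $(*)$ gives $I/J\otimes F(I/\m)\neq0$. Replace $\ca D$ by $\ca D_{I/J}$. Now $Z=0$, the unit is torsion-free, and $F(I/\m)\neq0$.

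These three properties survive faithfully flat base change. After trivializing the objects $L$, the object $FX$ is an iterated extension of copies of $I$ and $\Pi$. So $F(X\otimes P)$ is an iterated extension of $N$ copies of $P$, and Lemma~\ref{lemma:split} splits it.
\end{proof}

\subsection{Flatness of symmetric powers}\label{section:sym}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
Flatness can be checked at each prime, so we may assume that the category $\ca C$ is $\Zp$-linear. Put $Y=X\otimes P$. It is locally free in $\ca C_\Q$ by Lemma~\ref{lemma:char0}, and the objects $\Phi_QY$ are torsion-free. So Lemma~\ref{lemma:rank} applies. Passing to a factor of $\ca C$, we may assume that all trivializations of $Y$ in non-zero categories have the same rank $N$.

The object $\Sym^rY$ is the cokernel of
\[
f_Y\colon\bigoplus_{i=1}^{r-1}Y^{\otimes r}\to Y^{\otimes r},
\]
whose components are $1-(i\;\;i+1)$. Consider first the corresponding morphism $f_{P^N}$ in $\ca S_{(p)}$. Its cokernel is free over $\OO\otimes\Zp$ by Lemma~\ref{lemma:S}(ii). Hence its image $U$ has a dual, and both the surjection onto $U$ and the inclusion of $U$ are split over $\OO\otimes\Zp$. It follows that $c_j(f_{P^N})$ has content $\tau(\Phi_Q^jU)$. By Example~\ref{example:S}, we can choose $Q$ and $k$ such that
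\[
c_{k+1}(f_{P^N})=0\quad\text{and}\quad c_k(f_{P^N})\text{ has content }I .
\]

Both properties carry over to $f_Y$. The morphism $c_{k+1}(f_Y)$ vanishes in $\ca C_\Q$, where $Y$ is locally free. Its target is torsion-free, so it vanishes in $\ca C$. If $\m$ is a maximal ideal and $F$ is the functor of Proposition~\ref{prop:points}, then $F(c_k(f_Y))$ has content $I$. Since $F(I/\m)\neq0$, the morphism $c_k(f_Y)$ is non-zero modulo $\m$. Its content therefore lies in no maximal ideal. Lemma~\ref{lemma:cramer}(ii) shows that $\Sym^rY$ is flat.
\end{proof}

\subsection{Constructing a trivializing algebra}\label{section:trivialize}

\begin{proof}[Proof of Proposition~\ref{prop:trivialize}]
Fix $N$. We first find a substitute for the determinant. Over $T=\Sym(P^N\otimes(P^N)^\vee)\in\ca S$, the object $P^N$ has a universal endomorphism $t$. The identity of $P^N$ corresponds to an algebra morphism $\epsilon\colon T\to\OO$, and the cokernel of $t$ vanishes after base change along $\epsilon$. By Nakayama's lemma in $\ca S_T$, the annihilator of this cokernel contains an element $b$ with $\epsilon(b)=1$. It also contains $\Delta=n(b)$, and $\epsilon(\Delta)=1$. By Lemma~\ref{lemma:S}(iii) we can invert $\Delta$. Over $T[\Delta^{-1}]$ the morphism $t$ is an epimorphism, and it splits because $P$ is projective.

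Now let
\[
E=\Sym\bigl((P^N\otimes Y^\vee)\oplus(Y\otimes(P^N)^\vee)\bigr).
\]
This algebra is flat by (i), and over it there are universal morphisms $u\colon P^N\to Y$ and $v\colon Y\to P^N$. The composite $vu$ corresponds to an algebra morphism $T\to E$. Over $E[\Delta^{-1}]$, the morphism $v$ is a split epimorphism, so $Y\cong P^N\oplus Y'$. By Proposition~\ref{prop:nakayama}, $\tau(Y')$ is a direct summand of $E[\Delta^{-1}]$. Hence
\[
A_N=E[\Delta^{-1}]/\tau(Y')
\]
is a flat algebra over which $Y\cong P^N$.

Given $\m$, choose $F$ and $N$ as in (ii). An isomorphism $FY\cong P^N$ and its inverse define an algebra morphism $FE\to I$ which sends $\Delta$ to $1$ and kills $Y'$. It factors through $FA_N$. So $F(A_N/\m A_N)$ has the non-zero object $F(I/\m)$ as a retract. By Lemma~\ref{lemma:flat}(iii), the algebra $A_0\times\dots\times A_{N_0}$ is faithfully flat.
\end{proof}

\section{Super geometric categories in arbitrary characteristic}\label{section:torsion}

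In this section $\ca C$ is $\Zp$-linear, and its unit may have torsion. Let $V=\Q^{m|n}$ be the super vector space of the indicated dimension.

\begin{dfn}\label{dfn:superrank}
An object $Y\in\ca C$ with a dual has \emph{superrank $(m|n)$} if the following hold.
\begin{enumerate}
\item[(i)] The trace of $\id_Y$ is $m-n$. For all $k$, every element of $\Z[\Sigma_k]$ which kills $V^{\otimes k}$ also kills $Y^{\otimes k}$.
\item[(ii)] If $\Phi_Q(V)\neq0$, then $\tau(\Phi_QY)=I$.
\end{enumerate}
It has \emph{locally constant superrank} if $\ca C$ is a finite product of categories in each of which $Y$ has a superrank.
\end{dfn}

The object $P^N\in\ca S_{(p)}$ has superrank $(N|N)$. Having a given superrank is preserved by tensor functors and reflected by faithful exact ones.

\begin{prop}\label{prop:universal}
If $Y\in\ca C$ has superrank $(m|n)$, then $Y\otimes P\in\ca C^s$ is locally free.
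\end{prop}

\begin{proof}
Take the free additive $\Zp$-linear symmetric monoidal category on an object with a dual and of dimension $m-n$. Let $\ca T$ be its quotient by the kernel of the functor to super vector spaces which sends the generator to $V$. We call the generator of $\ca T$ again $V$. Duality identifies the non-zero morphism groups between mixed tensor powers in the free category with group algebras of symmetric groups. Condition~(i) therefore gives a symmetric monoidal functor $\ca T\to\ca C$ with $V\mapsto Y$.

Let $\widehat{\ca T}$ be the category of $\Zp$-linear presheaves on $\ca T$ with the convolution product. It is pre-geometric, its unit is torsion-free, and our functor extends to a tensor functor $F\colon\widehat{\ca T}\to\ca C$ \cite{IM_KELLY}. Let $\mathcal J$ consist of the finite products of trace ideals of the non-zero objects $\Phi_Q(Z)$ with $Z\in\ca T$, and put $\ca U=\widehat{\ca T}[\mathcal J^{-1}]$. The objects of $\ca T$ are Schur-finite and become $p$-uniform in $\ca U$. By Proposition~\ref{prop:nakayama}(i), $\ca U$ is admissible.

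We claim that $F$ factors through $\ca U$. Write $Z\in\ca T$ as a sum of mixed tensor powers and expand its tensor powers. Then $\Phi_Q(Z)$ is a sum of objects $(Q\otimes V^{\otimes a}\otimes(V^\vee)^{\otimes b})_G$, where $G$ is a Young subgroup which acts on the tensor powers through a homomorphism $G\to\Sigma_a\times\Sigma_b$. Extension of scalars turns $Q$ into a projective $\Zp[\Sigma_a\times\Sigma_b]$-module. Such a module is a sum of external tensor products of projective modules, since $\Q$ and $\mathbb F_p$ are splitting fields for symmetric groups (see \cite[Theorem~30.18]{CURTIS_REINER} for the passage from $\Z_p$ to $\Zp$). Hence $\Phi_Q(Z)$ is a sum of objects $\Phi_{Q_1}(V)\otimes\Phi_{Q_2}(V)^\vee$. If it is non-zero, condition~(ii) shows that its image in $\ca C$ has trace ideal $I$. The claim now follows from Lemma~\ref{lemma:localization}.

By the proof of Theorem~\ref{thm:main}, $V\otimes P$ is locally free in $\ca U^s$. Its image $Y\otimes P$ under $\ca U^s\to\ca C^s$ is locally free by Lemma~\ref{lemma:flat}(iv).
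\end{proof}

\begin{lemma}\label{lemma:summand}
In any $\ca S$-category, a direct summand $Y$ of $P^n$ with $Y\otimes\Pi\cong Y$ is locally free.
\end{lemma}

\begin{proof}
Let $B\in\ca S$ be the image of the unit under the right adjoint of the structure functor. The induced tensor functor out of $\ca S_B$ is fully faithful on direct summands of the $B\otimes P^n$. By Lemma~\ref{lemma:flat}(iv), we may therefore work in $\ca S_B$ and apply Proposition~\ref{prop:trivialize}. Its first condition follows from Lemma~\ref{lemma:S}(ii).

For the second, $B/\m$ is a field $K$ by Lemma~\ref{lemma:S}(iv), and $Y/\m Y$ is a direct summand of $(H\otimes_\OO K)^n$. In characteristic $2$ the ring $H\otimes_\OO K$ is local, so this module is free. In other characteristics it is free because $Y\otimes\Pi\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Suppose that the condition holds. Then every finitely generated object of $\ca D=\ca C^s$ is a quotient of an object of locally constant superrank. By Propositions~\ref{prop:universal} and \ref{prop:assembly}, $\ca D^s$ has a super fiber functor. Compose it with $\ca C\to\ca D\to\ca D^s$.

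Conversely, let $w\colon\ca C\to\ca S_B$ be a super fiber functor. It induces a faithful exact tensor functor $\ca C^s\to(\ca S_B)^s$. Two copies of $\ca S$ occur in the target. We write $P_1$ for the regular module of the inner copy and $P$ for that of the outer one.

Since $\ca S$ is admissible, $P_1\otimes P$ is locally free in $\ca S^s$. Its trace ideal is $I$. So there is a faithfully flat algebra in $(\ca S_B)^s$ over which $P$ is a summand of $P_1\otimes P$, and $P_1\otimes P$ is a summand of some $P^j$. If $X\in\ca C$ has a dual, then $wX\otimes P_1$ is finitely generated and projective in $\ca S_B$, hence a summand of some $P_1^n$. Over our algebra, $wX\otimes P$ is therefore a summand of $P^{jn}$, and Lemma~\ref{lemma:summand} applies.

We obtain a faithful exact tensor functor from $\ca C^s$ to a finite product of categories, in each of which $Y=X\otimes P$ becomes some $P^{N_i}$. This functor reflects the equation $\Ann(\Phi_QY)+\tau(\Phi_QY)=I$, so $Y$ satisfies the hypotheses of Lemma~\ref{lemma:rank}. On each of the resulting factors of $\ca C^s$, a faithful exact tensor functor sends $Y$ to $P^N$ for a single $N$. There $Y$ has superrank $(N|N)$.
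\end{proof}

\section{Applications}\label{section:applications}

\subsection{Tensor categories over a ring}

\begin{proof}[Proof of Corollary~\ref{cor:ring}]
If a subobject $\mathfrak aI$ of the unit is killed by an integer $n\neq0$, then $n\mathfrak a=0$ and so $\mathfrak a=0$. Thus $I$ is torsion-free. The bijection between ideals of $R$ and ideals of $\ca C$ preserves sums and products, and it localizes to one between the ideals of $R\otimes\Zp$ and those of $\ca C_{(p)}$. A trace ideal is finitely generated and idempotent. The corresponding ideal of $R\otimes\Zp$ has the same two properties, so it is generated by an idempotent. Hence the second half of Condition~(c) of Theorem~\ref{thm:main} always holds.
\end{proof}

\subsection{Categories which lift to characteristic zero}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
Let $\ca C$ be a lift over the local ring $(R,\mathfrak n)$. Let $X\in\ca C$ have a dual, and let $\overline X\in\ca A$ be its reduction. Take for $Q$ the Specht module of the partition $\mu_r$ of $n=(p-1)r(r+1)/2$ from Lemma~\ref{lemma:core}. Its block is a matrix algebra, so $\overline X^{\otimes n}$ contains $\operatorname{rank}(Q)$ copies of $\Phi_Q(\overline X)$ as a direct summand. The hook length formula gives
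\[
\operatorname{rank}(Q)\geq n!/(pr)^n\geq\bigl(n/(epr)\bigr)^n,
\]
and $n/r$ tends to infinity. By moderate growth, $\Phi_Q(\overline X)=0$ for large $r$. The preceding proof shows that $\tau(\Phi_QX)$ is $0$ or $I$. So $\Phi_Q(X)=0$, and $X$ is Schur-finite.

Corollary~\ref{cor:ring} gives a super fiber functor $\ca C\to\ca S_B$. Since it is faithful, $B/\mathfrak nB\neq0$, and by Lemma~\ref{lemma:S}(iv) this algebra has a field $K$ as a quotient. We obtain a tensor functor $\Ind(\ca A)\to\ca S_K$. It is exact on $\ca A$ by Lemma~\ref{lemma:flat}(ii), and faithful because non-zero objects of $\ca A$ have trace ideal $I$. The finite-dimensional objects of $\ca S_K$ are the super vector spaces if $p$ is odd, and they form $\Ver_4^+(K)$ if $p=2$.
\end{proof}

\subsection{Sharpness of Theorem~\ref{thm:main}}

\begin{example}
Schur-finiteness alone is not enough, even over $\Q$. Consider the category $\widehat{\ca T}_\Q$, where $\ca T$ is as in Proposition~\ref{prop:universal} with $m=n=1$. Its objects with duals are Schur-finite, and its unit is projective with endomorphism ring $\Q$. All endomorphisms of $V$ are scalars, and they have trace zero. So the evaluation of $V$ has no section and is not an epimorphism. Thus $\tau(V)$ is neither $0$ nor $I$, and it is not a direct summand.
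\end{example}

\begin{example}
The unit has to be torsion-free. For $p\geq5$, the category $\Ind(\Ver_p)$ has a simple unit and enough uniform objects, so it satisfies (b) and (c). It has no tensor functor to any $\ca S_K$, since its Frobenius--Perron dimensions are not all integers.
\end{example}

\begin{example}
The usual sign rule does not suffice at $2$. The category $\ca S$ is admissible. A faithful tensor functor from $\ca S$ to ordinary supermodules over a supercommutative ring would give a tensor functor to vector spaces over a field of characteristic $2$. The morphism $y\colon\Pi\to P$ has content $I$, so it would be sent to a non-zero vector. But $y^2=0$ in $\Sym^2P$, which is impossible in a polynomial ring.
\end{example}

\end{document}
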